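\documentclass[leqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\renewcommand{\theenumi}{\alph{enumi}}

\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\CC{\mathcal{C}}
\def\FF{\mathcal{F}}
\def\GG{\mathcal{G}}
\def\II{\mathcal{I}}
\def\KK{\mathcal{K}}
\def\OO{\mathcal{O}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\len}{length}

\begin{document}

\title[A Lefschetz theorem for Hilbert schemes of points]{A Lefschetz Theorem for Hilbert Schemes of Points on a Surface}
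\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a K3, Enriques or Mori dream surface. We prove that for all large $n$ the square of every ample line bundle on the Hilbert scheme $S^{[n]}$ is very ample. This follows from a numerical criterion for base points and embeddings which is valid on an arbitrary surface, and which extends to the boundary of the nef cone and beyond it. We give three applications:

1) There is a single integer $m$ such that $mL$ is very ample for every ample $L$ on every Hilbert scheme of points of every Enriques surface, nodal or not.

2) For $S$ and $n$ as above, Fujita's very ampleness conjecture holds on $S^{[n]}$ with the constant $4$ in place of $2n+2$.

3) On the generalized Kummer varieties of large dimension attached to an abelian surface, the square of every ample line bundle is very ample.
\end{abstract}

\maketitle
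\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
By a theorem of Lefschetz, if $L$ is ample on an abelian variety of any dimension, then $2L$ is base-point free and $3L$ is very ample. The same holds on K3 surfaces \cite{May,SD} and on Enriques surfaces \cite{CD}. It is natural to ask for such a theorem on the higher-dimensional $K$-trivial manifolds built from these surfaces; see \cite{Rie,AH} for the hyperk\"ahler case. General results give bounds that grow with the dimension. This is so for \cite{AS}, for the linear bound of \cite{Han}, and for Fujita's freeness conjecture, a proof of which is announced in \cite{OAI}.

For Hilbert schemes of points, Bridgeland stability has largely answered the question of \emph{which} line bundles are ample. Bayer and Macr\`i treated K3 surfaces \cite{BM1,BM2}, Nuer treated unnodal Enriques surfaces \cite{Nue} (see also \cite{NY}), and Bolognese, Huizenga, Lin, Riedl, Schmidt, Woolf and Zhao treated arbitrary surfaces for large $n$ \cite{BHL}. Write $\tilde D$ for the line bundle on $S^{[n]}$ induced by $D\in\Pic(S)$, and $2B$ for the divisor of non-reduced subschemes. Nuer's theorem says that on an unnodal Enriques surface $\tilde D-aB$ is nef exactly when $D$ is nef and $0\le na\le D.F$ for all half-pencils $F$. He then uses this to study linear systems on the surface.

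These methods produce numerical classes rather than sections. The linear system $|\tilde D-aB|$ on $S^{[n]}$ itself is well understood when $a=1$, where it is governed by the higher order very ampleness of $D$ \cite{BS,CG,Knu,Sze}. Sums of such line bundles have been used to study general polarized hyperk\"ahler manifolds \cite{Deb,Var,Pil}. But they do not fill the nef cone. As is pointed out in \cite{BHL}, its boundary typically lies out of their reach, and one would need a theory for vector bundles of higher rank. In this paper we supply the required bundles.

\subsection{Summary of main results}
If $H^1(S,\OO_S)=0$ and $n\ge2$, then every line bundle on $S^{[n]}$ has the form $\tilde D-aB$ with $a\in\Z$, and $a\geq1$ if it is ample. Our main result says that the pathologies seen for $a=1$ disappear as soon as $a\ge 2$.

\begin{Thm}\label{main}
Let $S$ be a projective K3 surface, an Enriques surface, or a Mori dream surface (for instance, any regular surface of Picard number one). There is an integer $n_0$ such that for all $n\ge n_0$, all $D\in\Pic(S)$ and all $a\ge2$:
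\begin{enumerate}
\item if $\tilde D-aB$ is nef on $S^{[n]}$, then it is base-point free;
\item if $\tilde D-aB$ is ample on $S^{[n]}$, then it is very ample.
\end{enumerate}
In particular, $mL$ is very ample for every ample line bundle $L$ on $S^{[n]}$ and every $m\ge2$.
\end{Thm}

The constant $2$ is optimal, since $L$ itself can have base points for arbitrarily large $n$ (Remark \ref{sharp}). No adjoint twist is needed, even when $S$ is of general type.

Theorem \ref{main} comes from a pointwise statement on an arbitrary smooth projective surface $S$. Fix a very ample $A$ with $A-K_S$ nef, and a real number $0<\epsilon\le\min\{1/4,1/A^2\}$. Let $\CC$ be the set of integral curves $C\subset S$ with $A.C\le2/\epsilon$. Call a real divisor class $h$ \emph{$n$-positive} if
\[
h-\epsilon nA\ \text{ is nef},\qquad\text{and}\qquad h.C\ge(\tfrac12+\epsilon)n\ \text{ for every integral curve }C.
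\]

\begin{Thm}\label{pointwise}
There is an integer $n_0$, depending only on $\epsilon$ and on the lattice $\Num(S)$ with its two classes $A$ and $K_S$, with the following property. Let $n\ge n_0$ and $M=\tilde D-aB$, where $a\ge2$ and $D/a$ is $n$-positive. For $Z\in S^{[n]}$ set
\[
b(Z)=\min_{C\in\CC}\ \bigl\{D.C-a\bigl(\len(Z\cap C)+p_a(C)-1\bigr)\bigr\}.
\]
\begin{enumerate}
\item If $b(Z)\ge0$, then $Z$ is not a base point of $|M|$.
\item If $b(Z)>0$, then $|M|$ is an embedding at $Z$.
\item If $Z$ is reduced, then the converses of (a) and (b) hold.
\end{enumerate}
\end{Thm}

Nefness asks for $D.C/a$ to be at least about $n$, and $n$-positivity only for a little more than $n/2$. So the theorem also applies to line bundles lying well outside the nef cone.

To prove it, we build for each $Z$ a vector bundle $V$ of rank $a$ and determinant $D$ with $H^1(V\otimes I_Z)=0$. The only obstruction comes from one curve $C$ containing most of $Z$. On $C$ we would like to use Lefschetz's own argument, and take $V$ to be a sum of general line bundles with prescribed product. These line bundles do not extend to $S$. Their \emph{sum} does extend, however, and we show that it can be extended with estimates independent of $a$. This uniformity is what allows us to treat all line bundles at once, however near the boundary of the nef cone they lie.

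Producing divisors on Hilbert schemes from bundles with interpolation is an idea of \cite{ABCH,Hui}, and separating points by such theta functions is familiar on moduli of bundles on curves \cite{EP}. We also use Reider's method \cite{Rei,BS} and the residual sequence of Hirschowitz's Horace method \cite{Hir}. The inequalities that describe the nef cone are those of \cite{BM1,Nue,BHL}; the new content is the existence of the sections.

\subsection{Applications}
For Enriques surfaces the bound does not depend on the surface, and the assumption in \cite{Nue} that the surface is unnodal is not needed.

\begin{Thm}\label{enriques}
One integer $n_0$ works in Theorem \ref{main} for all Enriques surfaces. Consequently there is an absolute constant $m_0$ such that $mL$ is very ample for every $m\ge m_0$, every Enriques surface $Y$, every $n\ge1$ and every ample $L$ on $Y^{[n]}$.
\end{Thm}

Fujita's conjecture predicts that $K_{S^{[n]}}+(2n+2)L$ is very ample. We show that Reider's bound for the surface already suffices.

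\begin{Cor}\label{fujita}
Let $S$ be as in Theorem \ref{main}. For all large $n$, the line bundle $K_{S^{[n]}}+mL$ is very ample for every ample $L$ on $S^{[n]}$ and every $m\ge4$.
\end{Cor}

We also cover the second standard series of hyperk\"ahler manifolds.

\begin{Cor}\label{kummer}
Let $T$ be an abelian surface. For all large $n$, the line bundle $mL$ is very ample for every ample $L$ on the generalized Kummer variety $\Kum_{n-1}(T)$ and every $m\ge2$.
\end{Cor}

\subsection{Open questions}
Our results fall short of a Lefschetz theorem for all hyperk\"ahler manifolds of K3$^{[n]}$-type, and we do not treat the other Bridgeland moduli spaces of \cite{BM1,Nue}. In particular we do not know whether Theorem \ref{enriques} holds on the other minimal models of $Y^{[n]}$. We have not computed $n_0$. It would be interesting to know whether $n_0=2$ works for unnodal Enriques surfaces, and whether $2L$ is projectively normal.

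\subsection{Outline of the paper}
Section \ref{sec:review} reviews line bundles and curves on $S^{[n]}$. Section \ref{sec:reider} contains a vanishing theorem, and Section \ref{sec:bundles} constructs the vector bundles. We prove Theorem \ref{pointwise} in Section \ref{sec:pointwise}, Theorem \ref{main} in Section \ref{sec:cone}, and Theorem \ref{enriques} in Section \ref{sec:enriques}. The two corollaries are proved in Section \ref{sec:applications}.

\subsection*{Notation and Convention}
We work over $\mathbb{C}$, and $S$ is a smooth projective surface. We mostly write line bundles additively and use the same letter for a line bundle and its numerical class. We say that $|M|$ is an \emph{embedding at} a point $Z$ if $Z$ is not a base point, for every $Z'\ne Z$ some section of $M$ vanishes at $Z'$ but not at $Z$, and the map defined by $|M|$ has injective differential at $Z$. If this holds at every point, then $M$ is very ample.

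\section{Review: Line bundles and curves on Hilbert schemes of points}\label{sec:review}

For $n\ge2$ the Hilbert scheme $S^{[n]}$ is smooth and projective of dimension $2n$, with tangent space $\Hom(I_Z,\OO_Z)$ at $Z$ and canonical bundle $\tilde K_S$. If $H^1(S,\OO_S)=0$, then $\Pic(S^{[n]})=\Pic(S)\oplus\Z B$ \cite{F1,F2}.

\subsection*{Sections from vector bundles}
A vector bundle $V$ of rank $a$ and determinant $D$ on $S$ gives a tautological bundle $V^{[n]}$ of rank $an$, with fibre $H^0(V\otimes\OO_Z)$ at $Z$. With $B$ defined by $\det\OO_S^{[n]}=-B$, one has \cite[Section 5]{EGL}
\begin{equation}\label{det}
\det V^{[n]}=\tilde D-aB.
\end{equation}

\begin{Lem}\label{theta}
Let $V$ be as above, put $M=\tilde D-aB$, and suppose that $H^1(V\otimes I_Z)=0$.
\begin{enumerate}
\item $Z$ is not a base point of $|M|$.
\end{enumerate}
Suppose in addition that $J\subset I_Z$ is an ideal sheaf with $H^0(V\otimes J)\neq H^0(V\otimes I_Z)$.
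\begin{enumerate}\setcounter{enumi}{1}
\item If $Z'\in S^{[n]}$ and $I_Z\cap I_{Z'}\subset J$, then some section of $M$ vanishes at $Z'$ but not at $Z$.
\item If $\varphi\in\Hom(I_Z,\OO_Z)$ and $\ker\varphi\subset J$, then the differential of the map defined by $|M|$ does not kill $\varphi$.
\end{enumerate}
\end{Lem}
\begin{proof}
The evaluation map $H^0(V)\otimes\OO\to V^{[n]}$ is surjective at $Z$. By \eqref{det} it induces a map $\bigwedge^{an}H^0(V)\to H^0(M)$, and $s_1\wedge\dots\wedge s_{an}$ is nonzero at a point exactly when the $s_i$ give a basis of the fibre of $V^{[n]}$ there. This proves (a).

For (b), suppose that $H^0(V\otimes I_{Z'})\subset H^0(V\otimes I_Z)$. Inside $H^0(V)$ the first space has codimension at most $an$ and the second has codimension exactly $an$, so they are equal. Then both lie in $H^0(V\otimes J)$, a contradiction. Hence some $s_1\in H^0(V)$ vanishes on $Z'$ but not on $Z$. Complete it to sections $s_1,\dots,s_{an}$ giving a basis of $H^0(V\otimes\OO_Z)$, and take their wedge product.

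For (c), the sections above are the Pl\"ucker coordinates of a morphism from a neighborhood of $Z$ to a Grassmannian. Up to sign, its differential sends $\varphi$ to the map $H^0(V\otimes I_Z)\to H^0(V\otimes\OO_Z)$ induced by $\varphi$. The kernel of this map lies in $H^0(V\otimes J)$, so the map is nonzero.
\end{proof}

\subsection*{Test curves}
The class $\tilde D-aB$ has degree $a$ on a general nontrivial fibre of the Hilbert--Chow morphism. It has degree $D.C$ on the curve obtained by moving one point along $C$ while fixing $n-1$ points off $C$. So if it is nef then $D$ is nef, and if it is ample then $a\ge1$. The curves that matter most come from pencils.

\begin{Lem}\label{pencil}
Let $C\subset S$ be an integral curve of arithmetic genus $g$. Let $Z=Z_1\sqcup Z_2\in S^{[n]}$, where $Z_1\subset C$ has length $\ell>g$ and $Z_2\cap C=\varnothing$. Then there is a nonconstant map $\P^1\to S^{[n]}$ through $Z$ on which $\tilde D-aB$ has degree $D.C-a(\ell+g-1)$, for all $D$ and all $a\ge1$.
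\end{Lem}
\begin{proof}
Let $\II\subset\OO_C$ be the ideal of $Z_1$. By duality,
\[\hom(\II,\OO_C)=h^1(\II\otimes\omega_C)\ge\ell+1-g\ge2.\]
Choose a pencil of homomorphisms containing the inclusion. Each nonzero member is injective, with cokernel of length $\ell$. So the cokernel of $\II\boxtimes\OO_{\P^1}(-1)\to\OO_{C\times\P^1}$ is a flat family of subschemes of $C$. It is nonconstant because $\II$ has only scalar endomorphisms. Add $Z_2$ to each member. For $V=\OO_S(D)\oplus\OO_S^{a-1}$, the degree of $V^{[n]}$ on this family is $\chi(V\otimes\II)=D.C+a(1-g-\ell)$.
\end{proof}

We will also need a standard fact about singular curves. Here $\Pic^d(C)$ is the irreducible variety of line bundles of degree $d$.

\begin{Lem}\label{general}
Let $\II$ be a torsion-free sheaf of rank one on an integral projective curve $C$. If $d+\chi(\II)\ge0$, then $H^1(\Lambda\otimes\II)=0$ for all $\Lambda$ in a nonempty open subset of $\Pic^d(C)$.
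\end{Lem}
\begin{proof}
The condition is open, and it can be met for $d\gg0$. Suppose it holds for some $\Lambda$ of degree $d+1$. Then $h^0(\Lambda\otimes\II)=d+1+\chi(\II)>0$. Twisting down by a general smooth point lowers both $h^0$ and $\chi$ by one, so $h^1$ stays zero.
\end{proof}

\section{A vanishing theorem of Reider type}\label{sec:reider}

In Sections \ref{sec:reider}--\ref{sec:pointwise} we fix $S$, $A$, $\epsilon$ and $\CC$ as in Theorem \ref{pointwise}. The words \emph{bounded} and \emph{$n$ large} refer to constants depending only on $\epsilon$ and $(\Num(S),A,K_S)$. These constants never depend on $n$, $a$, $D$ or $Z$.

For an ample class $H$, the Hodge index theorem shows that
\[\|x\|_H^2=2(H.x)^2/H^2-x^2\]
defines a Euclidean norm on $\Num(S)_\R$, and that $|x.y|\le\|x\|_H\|y\|_H$. We write $\|x\|=\|x\|_A$.

\begin{Lem}\label{norm}
Let $H$ be an ample line bundle with $H-K_S$ nef. Then $\|C\|_H\le3H.C$ for every integral curve $C$. Hence $3\|x\|_HH+x$ is nef for every $x\in\Num(S)_\R$.
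\end{Lem}
\begin{proof}
Put $d=H.C\ge1$. Adjunction gives $C^2\ge-2-K_S.C\ge-2-d$, so that $\|C\|_H^2\le2d^2+d+2\le9d^2$.
\end{proof}

In particular the curves in $\CC$ have bounded norm and bounded arithmetic genus. The set $\CC$ is not empty, since it contains a general member of $|A|$.

\begin{Def}
A finite subscheme $W\subset S$ is \emph{sparse} if $\len W\le n+1$ and $\len(W\cap C)\le\frac n2+1$ for every $C\in\CC$.
\end{Def}

\begin{Prop}\label{vanishing}
Let $n$ be large and let $h$ be $n$-positive. If $P$ is a line bundle with $P-(1-\frac\epsilon2)h$ nef, then $H^1(I_W(K_S+P))=0$ for every sparse $W$.
\end{Prop}
\begin{proof}
We first check that
\begin{equation}\label{sparse}
\len(W\cap\Gamma)\le(1-\epsilon)\,h.\Gamma
\end{equation}
for every nonzero effective divisor $\Gamma$. If $\Gamma\in\CC$, then the left side is at most $\frac n2+1$ and $h.\Gamma\ge(\frac12+\epsilon)n$. Otherwise, either $\Gamma$ is a sum of at least two integral curves or $A.\Gamma>2/\epsilon$. In both of these cases $h.\Gamma\ge(1+2\epsilon)n$, and the left side is at most $n+1$. So $\len(W\cap\Gamma)/h.\Gamma$ is always at most $(1+\frac2n)/(1+2\epsilon)$, which is at most $1-\epsilon$ for $n\ge4/\epsilon$.

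Next, $P-\frac12\epsilon nA$ is nef. So $P$ is ample and $P^2\ge\epsilon^2n^2/4$. We take $n$ so large that
\begin{equation}\label{big}
P^2\ge 8(n+1)/\epsilon.
\end{equation}

Suppose that the proposition fails. Choose $W_0\subset W$ minimal with $H^1(I_{W_0}(K_S+P))\ne0$, and let $k$ be its length. By Kodaira vanishing $1\le k\le n+1$. Serre duality gives a nonsplit extension
\[0\to\OO_S\to E\to I_{W_0}(P)\to0.\]
The double dual of $E$ is an extension of $I_{W'}(P)$ by $\OO_S$ for some $W'\subset W_0$, and our extension is pulled back from it. Minimality forces $W'=W_0$, so $E$ is locally free.

As $c_1(E)^2=P^2>4k=4c_2(E)$, Bogomolov's theorem (see \cite{Rei}) gives an exact sequence
\[0\to\OO_S(P-\Gamma)\to E\to I_{W''}(\Gamma)\to0\]
with $W''$ finite and $(P-2\Gamma).P>0$. Since $(P-\Gamma).P>0$, there is no nonzero map from $\OO_S(P-\Gamma)$ to $\OO_S$. So the map $\OO_S(P-\Gamma)\to I_{W_0}(P)$ is nonzero, and we may take $\Gamma$ to be an effective divisor containing $W_0$. Computing $c_2(E)$ and applying the Hodge index theorem, we get
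\[k\ \ge\ P.\Gamma-\Gamma^2\ \ge\ P.\Gamma\,\Bigl(1-\frac{P.\Gamma}{P^2}\Bigr).\]
The last factor exceeds $\frac12$, so $P.\Gamma<2(n+1)$. By \eqref{big} the last factor is then at least $1-\frac\epsilon4$. Therefore
\[\len(W\cap\Gamma)\ge k\ge(1-\tfrac\epsilon4)(1-\tfrac\epsilon2)\,h.\Gamma>(1-\epsilon)\,h.\Gamma,\]
contradicting \eqref{sparse}.
\end{proof}

\section{Vector bundles with prescribed restriction to a curve}\label{sec:bundles}

We first extend a sum of line bundles from $C$ to $S$ when the rank is fixed. The extension is an elementary modification along an auxiliary curve.

\begin{Lem}\label{extension}
For each $r\ge2$ there is a constant $c$, depending only on $r$, $\epsilon$ and $(\Num(S),A,K_S)$, with the following property. Let $C\in\CC$, let $\Sigma\subset S$ be a finite set, and let $\Delta\in\Pic(S)$. Let $\Lambda_1,\dots,\Lambda_r$ be line bundles on $C$ with
\[\Lambda_1\otimes\dots\otimes\Lambda_r\cong\Delta|_C,\qquad|\deg\Lambda_i-\Delta.C/r|\le1.\]
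Then there is a vector bundle $V$ on $S$ with $\det V\cong\Delta$ and $V|_C\cong\bigoplus\Lambda_i$, which fits into an exact sequence
\begin{equation}\label{sandwich}
0\to\OO_S(N-G)^{\oplus r}\to V\to\KK\otimes\OO_G(N)\to0.
\end{equation}
Here $N\in\Pic(S)$ satisfies $\|N-\Delta/r\|\le c$, $G$ is a smooth connected curve disjoint from $\Sigma$ with $\|G\|\le c$, and $\KK$ is a vector bundle on $G$ all of whose quotient bundles have degree at least $-c$.
\end{Lem}
\begin{proof}
Let $g=p_a(C)$. Choose a line bundle $N_0$ at bounded distance from $\Delta/r$, and put $N=N_0+\lambda A$ and $\GG=rN-\Delta$. By Lemma \ref{norm} we can fix the integer $\lambda$, depending only on the allowed data, so that $\GG$ is ample, $\GG-C-K_S-4A$ is nef, and $\GG.C\ge r(2g+2)$. Then $\GG-C$ is very ample by Reider's theorem, and $H^1(S,\GG-C)=0$ by Kodaira vanishing.

\emph{The curve $G$.} The line bundle $N|_C\otimes\Lambda_i^{-1}$ has degree at least $\GG.C/r-1\ge2g+1$, so it is very ample on $C$ \cite[Theorem 1.1]{CFHR}. Choose reduced divisors $T_i\in|N|_C\otimes\Lambda_i^{-1}|$ in the smooth locus of $C$, disjoint from each other and from $\Sigma$. Their sum $T$ is the divisor of a section of $\GG|_C$, and this section lifts to some $\sigma\in H^0(S,\GG)$.

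The linear system spanned by $\sigma$ and $H^0(S,\GG-C)\subset H^0(S,\GG)$ has base locus $T$. Let $G$ be a general member. It avoids $\Sigma$, and it is smooth outside $T$ by Bertini's theorem. It cuts out the reduced divisor $T$ on $C$, so it is also smooth, and transversal to $C$, at the points of $T$. It is connected because it is ample.

\emph{The modification.} Let $Q$ be a line bundle on $G$ of degree $2g(G)+\deg T$. For each $i$ the line bundle $Q(T_i-T)$ is base-point free. Let $q_i$ be a general section of it, viewed as a section of $Q$. Then $q_i$ vanishes on $T_j$ for $j\ne i$, and at no point of $T_i$. Moreover $q_1$ and $q_2$ have no common zero outside $T$; here we use $r\ge2$. So $(q_1,\dots,q_r)\colon\OO_G^{\oplus r}\to Q$ is surjective. Let $\KK$ be its kernel, and set
\[V=\ker\bigl(\OO_S(N)^{\oplus r}\to Q\otimes\OO_G(N)\bigr).\]
This sheaf is locally free, has determinant $rN-G=\Delta$, and fits into \eqref{sandwich}. Subsheaves of $\KK\subset\OO_G^{\oplus r}$ have degree at most zero, so quotients of $\KK$ have degree at least $\deg\KK=-\deg Q$. Both $\|G\|$ and $\deg Q$ are bounded in terms of the allowed data.

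\emph{The restriction to $C$.} A local equation of $C$ is a non-zero-divisor on $Q$. Hence $V|_C$ is the kernel of $\OO_C(N)^{\oplus r}\to Q\otimes\OO_T(N)$. At a point of $T_i$ this map is nonzero on the $i$-th summand and zero on the others. So $V|_C=\bigoplus\OO_C(N)(-T_i)\cong\bigoplus\Lambda_i$.
\end{proof}

The constant $c$ grows with the rank, and our rank $a$ is unbounded. We therefore cut $D$ into pieces of bounded rank, without losing any degree on $C$.

\begin{Lem}\label{blocks}
Let $a\ge2$, let $h=D/a$ be $n$-positive, and let $C\in\CC$. Write $D.C=d_1+\dots+d_a$ with each $d_i\in\{\lfloor h.C\rfloor,\lceil h.C\rceil\}$. Then there are a partition of $\{1,\dots,a\}$ into sets $J_1,\dots,J_k$ of bounded sizes $r_j\ge2$, line bundles $D_1,\dots,D_k$ with sum $D$, and real numbers $t_j\ge1-\frac2n$, such that
\[D_j.C=\sum_{i\in J_j}d_i\qquad\text{and}\qquad\|D_j/r_j-t_jh\|\ \text{ is bounded}.\]
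\end{Lem}
\begin{proof}
Let $e=A.C\le2/\epsilon$. As long as at least $4e+2$ indices remain, some $2e$ of them have the same value $d_i$, and we remove these as a block. Between $2$ and $4e+1$ indices are left at the end, and they form $J_k$.

Let $s_j$ be the sum of the $d_i$ over $J_1\cup\dots\cup J_j$. For $0<j<k$ it is divisible by $e$, and the real class
\[x_j=\frac{s_j}{D.C}\,D-\frac{s_j}e\,A\]
is orthogonal to $C$. Since $\|C\|$ is bounded, the lattice $C^\perp\subset\Num(S)$ has bounded covering radius. Choose a line bundle $E_j$ with $E_j.C=0$ at bounded distance from $x_j$, and put $R_j=E_j+(s_j/e)A$. Put also $s_0=0$, $R_0=0$ and $R_k=D$. For every $j$ we then have $R_j.C=s_j$, and $R_j$ is at bounded distance from $(s_j/D.C)D$.

Now take $D_j=R_j-R_{j-1}$ and $t_j=(s_j-s_{j-1})/(r_j\,h.C)$. We have $t_j\ge1-1/h.C\ge1-\frac2n$.
\end{proof}

\begin{Prop}\label{bundles}
Let $n$ be large, and let $a$, $D$, $C$ and $d_i$ be as in Lemma \ref{blocks}. Let $U_i\subset\Pic^{d_i}(C)$ be nonempty open subsets, and let $\Sigma\subset S$ be a finite set. Then there is a vector bundle $V$ of rank $a$ and determinant $D$ such that
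\begin{enumerate}
\item $V|_C\cong\Lambda_1\oplus\dots\oplus\Lambda_a$ with $\Lambda_i\in U_i$;
\item $H^1(V(-C)\otimes I_W)=0$ for every sparse $W$ supported in $\Sigma$.
\end{enumerate}
\end{Prop}
\begin{proof}
Take $J_j$, $D_j$ and $t_j$ from Lemma \ref{blocks}. For each $j$ we can choose $\Lambda_i\in U_i$, for $i\in J_j$, with tensor product $D_j|_C$. Indeed, after fixing all but two of them, this amounts to choosing a point in the intersection of two nonempty open subsets of an irreducible variety. Let $V_j$ be the bundle given by Lemma \ref{extension} for these data, with corresponding $N_j$, $G_j$ and $\KK_j$. Then $V=\bigoplus V_j$ has rank $a$ and determinant $D$, and satisfies (a).

Since the $r_j$ are bounded, so are $\|N_j-t_jh\|$ and $\|G_j\|$. As $W$ is disjoint from $G_j$, the sequence \eqref{sandwich} gives an exact sequence
\[0\to I_W(N_j-G_j-C)^{\oplus r_j}\to V_j(-C)\otimes I_W\to\KK_j\otimes\OO_{G_j}(N_j-C)\to0.\]
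We show that the two outer terms have no $H^1$.

Put $P=N_j-G_j-C-K_S$, so that $P=t_jh+x$ with $\|x\|$ bounded. For large $n$ we have $t_j\ge1-\frac\epsilon4$. So $P-(1-\frac\epsilon2)h$ is the sum of a nef class and $\frac14\epsilon^2nA+x$, and the latter is nef for large $n$ by Lemma \ref{norm}. Proposition \ref{vanishing} now applies to the left-hand term.

If the right-hand term had nonzero $H^1$, then by Serre duality $\KK_j$ would have a quotient line bundle of degree at most $2g(G_j)-2-(N_j-C).G_j$. But $(N_j-C).G_j$ is at least $\frac12\epsilon n$ minus a bounded number, while $g(G_j)$ is bounded and the degrees of quotients of $\KK_j$ are bounded below. This is impossible for large $n$.
\end{proof}

\section{Base points and embeddings on an arbitrary surface}\label{sec:pointwise}

For a finite subscheme $W$ and a curve $C$, let $W^{\mathrm{res}}\subset W$ be the residual subscheme, with ideal $(I_W:I_C)$. There is an exact sequence
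\begin{equation}\label{residual}
0\to I_{W^{\mathrm{res}}}(-C)\to I_W\to I_{W\cap C/C}\to0,
\end{equation}
and $\len W=\len W^{\mathrm{res}}+\len(W\cap C)$.

\begin{proof}[Proof of Theorem \ref{pointwise}]
Put $h=D/a$. Choose $C\in\CC$ for which $\ell=\len(Z\cap C)$ is maximal. Let $g=p_a(C)$ and $\II=I_{Z\cap C/C}$, so that $\chi(\II)=1-g-\ell$. For every $C'\in\CC$ we have
\begin{equation}\label{half}
\len(Z^{\mathrm{res}}\cap C')\le\min\{n-\ell,\ \ell\}\le n/2,
\end{equation}
because $Z^{\mathrm{res}}$ has length $n-\ell$ and is contained in $Z$. So $Z^{\mathrm{res}}$ is sparse. Write $D.C=\sum d_i$ as in Lemma \ref{blocks}, ordered so that $d_1=\lceil h.C\rceil$.

(a) Since $b(Z)\ge0$, we have $h.C\ge\ell+g-1$, and hence $d_i+\chi(\II)\ge0$ for all $i$. By Lemma \ref{general}, the open set
\[U_i=\{\Lambda\in\Pic^{d_i}(C):H^1(\Lambda\otimes\II)=0\}\]
is nonempty. Let $V$ be given by Proposition \ref{bundles}, with $\Sigma$ the support of $Z$. Tensoring \eqref{residual} for $Z$ with $V$ shows that $H^1(V\otimes I_Z)=0$. Now apply Lemma \ref{theta}(a).

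(b) Let $Z'\ne Z$ be a point of $S^{[n]}$, or let $\varphi\in\Hom(I_Z,\OO_Z)$ be nonzero. Then $I_Z\cap I_{Z'}$, respectively $\ker\varphi$, is a proper subsheaf of $I_Z$ of finite colength. So it lies in an ideal $I_W\subset I_Z$, where $W$ has length $n+1$. By Lemma \ref{theta} it suffices to find $V$ of rank $a$ and determinant $D$ with
\begin{equation}\label{goal}
H^1(V\otimes I_Z)=0\qquad\text{and}\qquad H^0(V\otimes I_W)\ne H^0(V\otimes I_Z).
\end{equation}
Put $\II'=I_{W\cap C/C}$. It has colength at most one in $\II$. Since $b(Z)>0$ we have $d_1\ge\ell+g$, so $d_1+\chi(\II')\ge0$. Construct $V$ as in (a), with $\Sigma$ the support of $W$, after shrinking $U_1$ so that also $H^1(\Lambda_1\otimes\II')=0$. The first condition in \eqref{goal} holds as before. For the second there are two cases.

Suppose that $\II'=\II$. Then $W^{\mathrm{res}}$ contains $Z^{\mathrm{res}}$ with colength one, so it is sparse by \eqref{half}. Hence \eqref{residual} for $W$ gives $H^1(V\otimes I_W)=0$. Thus $H^0(V\otimes I_Z)$ surjects onto $H^0(V\otimes I_Z/I_W)\ne0$.

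Suppose that $\II'\ne\II$. As $H^1(\Lambda_1\otimes\II')=0$, some section of $\Lambda_1\otimes\II$ does not lie in $\Lambda_1\otimes\II'$. Regard it as a section of $V\otimes\II$. It lifts to $H^0(V\otimes I_Z)$ because $H^1(V(-C)\otimes I_{Z^{\mathrm{res}}})=0$. The lift does not vanish on $W\cap C$, so it does not lie in $H^0(V\otimes I_W)$.

(c) Let $Z$ be reduced with $b(Z)\le0$, and let $C'\in\CC$ compute $b(Z)$. Then
\[\len(Z\cap C')\ge h.C'-p_a(C')+1>p_a(C')\]
for large $n$. By Lemma \ref{pencil} there is a rational curve through $Z$ on which $M$ has degree $b(Z)$. If this degree is negative then $Z$ is a base point, and if it is zero then $|M|$ is not an embedding at $Z$.
\end{proof}

\section{The whole nef cone}\label{sec:cone}

To deduce Theorem \ref{main} we show that one value of $\epsilon$ works for all nef line bundles with $a\geq1$, up to automorphisms. In this section $\Pi\subset\Num(S)_\R$ is a cone generated by finitely many semiample classes $P_1,\dots,P_k$ whose sum is ample. As before, $A$ is very ample and $A-K_S$ is nef.

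\begin{Lem}\label{polyhedral}
There are a finite set $\FF$ of integral curves and a number $\delta>0$ with the following property. If $t>0$, $h\in\Pi$ and $h.C\ge t$ for all $C\in\FF$, then $h-\delta tA$ is nef.
\end{Lem}
\begin{proof}
For $I\subset\{1,\dots,k\}$ put $P_I=\sum_{i\in I}P_i$. If the semiample class $P_I$ is not ample, choose an integral curve $C_I$ with $P_I.C_I=0$. Let $\FF$ consist of these curves, and let $\mu$ be the largest degree of $P_1+\dots+P_k$ on them. Choose $\delta$ so that $P_I-2\mu\delta A$ is nef whenever $P_I$ is ample.

Write $h=\sum x_iP_i$ with $x_i\ge0$, and let $I=\{i:x_i\ge t/(2\mu)\}$. If $P_I$ were not ample, then $P_i.C_I=0$ for $i\in I$, and so $h.C_I\le t/2$. Hence $P_I$ is ample. As $h-\frac t{2\mu}P_I$ is nef, so is $h-\delta tA$.
\end{proof}

Given $n$, $D$ and $a$, put
\[\beta(C)=D.C-a(n+p_a(C)-1).\]
For an integral curve $C$ with $p_a(C)<n$, this is the degree of $\tilde D-aB$ on the curves of Lemma \ref{pencil} with $Z\subset C$.

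\begin{Prop}\label{cone}
There is an integer $n_0$, depending only on $(\Num(S),A,K_S)$, on $\delta$ and on the largest arithmetic genus of a curve in $\FF$, with the following property. Let $n\ge n_0$, $D\in\Pi$ and $a\ge2$, and assume that
\begin{equation}\label{beta}
\beta(C)\ge0\quad\text{for every integral curve $C$ with }p_a(C)<n.
\end{equation}
Then $|\tilde D-aB|$ is base-point free. It fails to be an embedding at $Z$ if and only if $Z$ is contained in an integral curve $C$ with $p_a(C)<n$ and $\beta(C)=0$.
\end{Prop}
\begin{proof}
Take $\epsilon=\min\{\delta/4,1/4,1/A^2\}$, and take $n$ larger than the arithmetic genus of every curve in $\FF\cup\CC$. Put $h=D/a$. By \eqref{beta} we have $h.C\ge n-1$ for all $C\in\FF\cup\CC$. Lemma \ref{polyhedral} gives the first of the two statements
\begin{equation}\label{slack}
h-2\epsilon nA\ \text{ is nef},\qquad h.C\ge n-1\ \text{ for every integral curve }C.
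\end{equation}
The second follows, since the first gives $h.C>4n$ for $C\notin\CC$. So $h$ is $n$-positive for $n\geq4$, and Theorem \ref{pointwise} applies.

For $C\in\CC$, the corresponding term in the definition of $b(Z)$ equals $\beta(C)+a(n-\len(Z\cap C))$. It is nonnegative, and it vanishes only if $\beta(C)=0$ and $Z\subset C$. This proves base-point freeness and the ``only if'' statement. The ``if'' statement follows from Lemma \ref{pencil}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We claim that there is a cone $\Pi$ as above such that every nef line bundle on $S$ is carried into $\Pi$ by an automorphism. On a Mori dream surface we take $\Pi=\Nef(S)$. On a K3 or Enriques surface every nef line bundle is semiample, and the claim is the cone theorem of Sterk and Namikawa \cite{Ste,Nam}; see also \cite[Theorem 2.1]{Kaw}.

Let $\tilde D-aB$ be nef, with $a\ge2$. Then $D$ is nef. Automorphisms of $S$ act on $S^{[n]}$ and preserve $B$, so we may assume that $D\in\Pi$. By Lemma \ref{pencil} the inequalities \eqref{beta} hold, and they are strict if $\tilde D-aB$ is ample. So (a) and (b) follow from Proposition \ref{cone}. For the last statement, $H^1(S,\OO_S)=0$, so any ample $L$ is of the form $\tilde D-aB$ with $a\ge1$. Now apply (b) to $mL$.
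\end{proof}

\begin{Rem}\label{sharp}
The hypothesis $a\ge2$ cannot be dropped. Let $S$ be a K3 surface with $\Pic(S)=\Z H$ and $H^2=2g-2>0$. For large $s$ put $n=s(2g-2)-g$ and $L=s\tilde H-B$. Then $\beta(C)=1$ for $C\in|H|$. For $C\in|kH|$ with $k\ge2$ and $p_a(C)<n$ we have $\beta(C)>k(n+g)-2n>0$. By Proposition \ref{cone}, $2L$ is very ample, so $L$ is ample.

Now take a smooth $C\in|H|$ and a divisor $Z\subset C$ of degree $n$ such that the line bundle $\OO_C(sH-Z)$, which has degree $g$, is special. Then $Z$ does not impose independent conditions on $|sH|$. Since $H^0(L)=\bigwedge^nH^0(S,sH)$ \cite[Section 5]{EGL}, $Z$ is a base point of $|L|$.
\end{Rem}

\section{Hilbert schemes of points on an Enriques surface}\label{sec:enriques}

Let $Y$ be an Enriques surface. We recall some facts from \cite{CD}. The lattice $\Num(Y)$ is $U\oplus E_8(-1)$. The hyperplanes orthogonal to its $(-2)$-vectors cut the positive cone into chambers, and the Weyl group permutes these transitively. A closed chamber is generated by ten primitive vectors $P_1,\dots,P_{10}$, exactly one of which is isotropic. The nef cone is cut out of the closed positive cone by the $(-2)$-curves, so a closed chamber that contains an ample class lies in $\Nef(Y)$. Finally, a primitive isotropic nef class is the class of a half-pencil.

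\begin{proof}[Proof of Theorem \ref{enriques}]
Let $n\ge2$ and let $\tilde D-aB$ be nef on $Y^{[n]}$, with $a\ge2$. Then $D$ is nef. By Lemma \ref{pencil} it is positive on all integral curves of arithmetic genus at most one, hence on all $(-2)$-curves and half-pencils. So $D$ is ample. Let $\Pi$ be a closed chamber containing $D$. Its generators $P_i$ are nef, hence semiample, and their sum $H$ is ample. Put $A=4H$, which is very ample by Reider's theorem. Up to isometry, the data $(\Num(Y),A,K_Y,P_1,\dots,P_{10})$ depend neither on $Y$ nor on $D$.

As in the proof of Theorem \ref{main}, we conclude by Proposition \ref{cone}. To get a uniform $n_0$ we must make the choices in Lemma \ref{polyhedral} uniformly. Let $F$ be a half-pencil representing the isotropic generator of $\Pi$, and suppose that $P_I$ is not ample.
\begin{itemize}
\item If $P_I^2=0$, then $P_I$ is $0$ or $F$. Take for $C_I$ a component of $F$. Then $H.C_I\le H.F$.
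\item If $P_I^2>0$, then $C_I$ is a $(-2)$-curve. Its class is one of the finitely many $(-2)$-vectors in the negative definite lattice $P_I^\perp$.
\end{itemize}
So $p_a(C_I)\le1$, and $\mu$ is at most an absolute constant. If $P_I$ is ample, then $3\|A\|_{P_I}P_I-A$ is nef by Lemma \ref{norm}. Hence $\delta$ can be taken to be an absolute constant, and so can $n_0$.

For $n\ge n_0$ it follows that $mL$ is very ample for all $m\ge2$. For $n<n_0$, the manifold $Y^{[n]}$ has dimension $d<2n_0$ and numerically trivial canonical bundle $K$. By \cite{AS}, $kL$ is base-point free for some $k$ depending only on $d$. By \cite[Example 1.8.23]{Laz}, $K+(d+2)kL+N$ is very ample for every nef $N$. So $mL$ is very ample for all $m\ge(d+2)k$, and we take $m_0$ to be the largest of these finitely many bounds.
\end{proof}

\section{Applications to linear systems}\label{sec:applications}

\begin{proof}[Proof of Corollary \ref{fujita}]
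Write $L=\tilde D-aB$ with $a\ge1$, and put $h=D/a$. We may assume that $D\in\Pi$. Keep $\epsilon$ and $\CC$ from the proof of Proposition \ref{cone}. For large $n$ we have $\beta(C)\ge1$ for all $C\in\CC$, and \eqref{slack} holds, since its proof did not use $a\ge2$. We have
\[K_{S^{[n]}}+mL=\widetilde{K_S+mD}-maB.\]
By \eqref{slack} and Lemma \ref{norm}, the class $h+K_S/(ma)$ is $n$-positive for large $n$. So by Theorem \ref{pointwise}(b) it suffices to show that $K_S.C+m\beta(C)>0$ for all $C\in\CC$.

This is clear if $-K_S.C\le3$, so suppose that $-K_S.C\ge4$. By Mori's cone theorem, every $K_S$-negative extremal ray is spanned by a curve of anticanonical degree at most $3$. By \eqref{slack}, the class $K_S+\frac3{n-1}h$ is therefore nef. Hence $h.C\ge\frac43(n-1)$ and $\beta(C)\ge\frac13(n-1)-p_a(C)$. This exceeds the bounded number $-K_S.C$ when $n$ is large.
\end{proof}

\begin{Rem}
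The constant $4$ is optimal. If $H$ is a line in $\P^2$, then $L=n\tilde H-B$ is ample on $(\P^2)^{[n]}$ \cite{ABCH}. But $K+3L=3((n-1)\tilde H-B)$ has degree zero on a pencil of collinear subschemes.
\end{Rem}

\begin{proof}[Proof of Corollary \ref{kummer}]
Recall that $X=\Kum_{n-1}(T)$ is the fibre over $0$ of the summation map $T^{[n]}\to T$. For $n\ge3$, every line bundle on $X$ is the restriction of some $\tilde D-aB$ \cite{Bea,Yos}. Suppose that this restriction $L$ is ample.

As $X$ contains general nontrivial fibres of the Hilbert--Chow morphism, $a\ge1$. Given an integral curve $C\subset T$, choose general points $p_1,\dots,p_n$ with sum zero. Then $x\mapsto\{p_1+x,p_2-x,p_3,\dots,p_n\}$ maps $C$ into the locus of reduced subschemes in $X$, and $L$ has degree $2D.C$ on it. So $D$ is nef.

Nef classes on $T$ are numerically semiample. By \cite[Theorem 2.1]{Kaw} there is a cone $\Pi$ as in Section \ref{sec:cone} into which every nef line bundle is carried by an automorphism of $T$. Translations act trivially on $\Num(T)$, so we may take this automorphism to fix $0$. It then preserves $X$, and we may assume that $D\in\Pi$.

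The curves of Lemma \ref{pencil} are rational, so each lies in a fibre of the summation map, and a translation moves it into $X$. Hence $\beta(C)>0$ for every integral curve $C$ with $p_a(C)<n$. By Proposition \ref{cone}, $m(\tilde D-aB)$ is very ample on $T^{[n]}$ for $m\ge2$ and large $n$. So is its restriction to $X$.
\end{proof}

\end{document}
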